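\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\bc}{\mathbf c}
\newcommand{\bx}{\mathbf x}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\lz}{\preccurlyeq}
\newcommand{\sums}{\sideset{}{^*}\sum}
\numberwithin{equation}{section}

\begin{document}
\title{The asymptotic formula for sums of seven cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove unconditionally the Hardy--Littlewood asymptotic formula for the number of representations of a large integer as a sum of seven positive cubes. We also obtain a power-saving error term for eight cubes, and lower Hua's exponent $7/2$ for the sixth moment of the cubic Weyl sum to $10/3$. The proof starts from the $q$-analogue of van der Corput's method, averaged over prime moduli.
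\end{abstract}

\section{Introduction}

Let $R_s(n)$ be the number of solutions of $x_1^3+\dots+x_s^3=n$ in positive integers. Write $e(t)=e^{2\pi it}$ and
\[
S(q,a)=\sum_{x\bmod q}e(ax^3/q),\qquad
\mathfrak S_s(n)=\sum_{q\ge1}\ \sums_{a\bmod q}\bigl(q^{-1}S(q,a)\bigr)^se(-an/q),
\]
where the star means $(a,q)=1$. For $s\ge7$ one has $\mathfrak S_s(n)\asymp1$ \cite[Chapter 4]{Vbook}. The expected asymptotic formula is
\begin{equation}\label{HL}
R_s(n)\sim\frac{\Gamma(4/3)^s}{\Gamma(s/3)}\,\mathfrak S_s(n)\,n^{s/3-1}.
\end{equation}

\subsection*{Previous results}
Hardy and Littlewood \cite{HL} proved \eqref{HL} for $s\ge9$. Vaughan \cite{V86} proved it for $s=8$ in 1986. His error term saves a power of $\log n$, and Boklan \cite{Bok} improved that power. For $s=7$, Linnik \cite{Lin} showed that $R_7(n)>0$ for large $n$, and Vaughan \cite{V89} showed that $R_7(n)\gg n^{4/3}$. Hooley \cite{Ho86} proved \eqref{HL} for $s=7$ under unproved hypotheses on certain Hasse--Weil $L$-functions, including the Riemann hypothesis for them. Glas and Hochfilzer \cite{GH} proved a function field analogue. To my knowledge, eight has remained the least number of cubes for which \eqref{HL} is known unconditionally.

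Let $I_6(N)$ be the number of solutions of $x_1^3+x_2^3+x_3^3=x_4^3+x_5^3+x_6^3$ with $1\le x_i\le N$. Hua's lemma \cite{Hua} of 1938 gives $I_6(N)\ll N^{7/2+\ep}$. The best unconditional bound I know of is Vaughan's $I_6(N)\ll N^{7/2}(\log N)^{\ep-5/2}$ \cite{V21}. The bound $N^{3+\ep}$ is known under hypotheses on $L$-functions (Hooley \cite{Ho97}, Heath-Brown \cite{HB98}), or under a conjectural large sieve inequality (Wang \cite{Wang}).

\subsection*{New results}
All the following results are unconditional.

\begin{theorem}\label{thm7}
For $n\ge2$,
\[
R_7(n)=\frac{\Gamma(4/3)^7}{\Gamma(7/3)}\,\mathfrak S_7(n)\,n^{4/3}
+O\bigl(n^{4/3}(\log n)^{-1/2}\bigr).
\]
\end{theorem}

\begin{theorem}\label{thm68}
For $N\ge2$ we have $I_6(N)\ll N^{10/3}(\log N)^{-1/3}$. Moreover, for every $\ep>0$,
\[
R_8(n)=\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\,\mathfrak S_8(n)\,n^{5/3}+O_\ep(n^{14/9+\ep}).
\]
\end{theorem}

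Both follow from a majorant for the cubic Weyl sum. Fix a smooth non-increasing function $\phi$ on $\R$ with $\phi=1$ on $(-\infty,1]$ and $\phi=0$ on $[2,\infty)$. Put $w(t)=\phi(t)-\phi(2t)$, which is supported in $[1/2,2]$, and
\[
f_N(\alpha)=\sum_x w(x/N)e(\alpha x^3).
\]
Norms $\|\cdot\|_s$ are taken on $\T=\R/\Z$.

\begin{theorem}\label{major}
Fix $0<\delta\le1/100$. Let $N$ be a large real number, and put $V=N^{4/3}(\log N)^{-1/3}$. There are functions $F_1,F_2\ge0$ on $\T$ such that
\[
|f_N(\alpha)|^2\ll V+F_1(\alpha)+F_2(\alpha),\qquad
\|F_1\|_4^4\ll_\delta N^2V^2,\qquad \|F_2\|_2^2\ll_\delta N^{5/3+2\delta}.
\]
\end{theorem}

\subsection*{The method}
Heath-Brown \cite{HB10} bounded the cubic Weyl sum by the $q$-analogue of van der Corput's method. One differences only along multiples of a chosen modulus, and then completes the resulting sums. His modulus is a factor of the denominator of a rational approximation to $\alpha$. This restricts his application, and its descendants such as \cite{FG}, to special $\alpha$.

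We difference along multiples of $2p$, for every $\alpha$, and average over primes $p$ of size about $N^{1/3}$. The factorization then appears in the frequencies instead of the denominator:
\begin{equation}\label{diff}
(z+ph)^3-(z-ph)^3=h\,(6pz^2+2p^3h^2).
\end{equation}
For fixed $h$, the sum over $p$ and $z$ has period $1/h$ in $\alpha$. Functions with different periods are almost orthogonal, and they remain so when the major arcs of each are removed. It therefore suffices to bound a fourth moment of each piece on its own minor arcs, on average over $h$.

The bracket in \eqref{diff} is quadratic in $(z,h)$, so this is a question about quadratic forms in five variables. Completion leads to quadratic Dirichlet $L$-functions, for which Heath-Brown's mean value theorem \cite{HB95} suffices. In powers of $N$, the outcome is exactly borderline for seven cubes. We gain a logarithm by moving the small prime factors of $h$ into the inner sum.

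Several other ideas are borrowed. The interpolation in Lemma \ref{orth} is standard in restriction theory; compare \cite{TVV}. Section \ref{sec5} is a double Kloosterman refinement, and its treatment of complete sums and of derivatives in $q$ follows Heath-Brown \cite{HB96}. Using prime factors to gain logarithms in a borderline problem is in the spirit of Vaughan \cite{V86}. We do not use the Pell approximations or the $abc$-conjecture that appear in \cite{HB10}, and we do not improve Weyl's pointwise bound.

\section{Notation and tools}

Fix $\delta$ as in Theorem \ref{major}, and let $\eta>0$ be sufficiently small in terms of $\delta$. Put
\[
L=\log N,\quad D=(N/L)^{1/3},\quad M=N/D,\quad Q=ND^{1/2},\quad R=N^{2/3+\delta},\quad Z=\lceil N^\eta\rceil .
\]
Let $\cP$ be the set of primes in $(D,2D]$, so that $|\cP|\asymp D/L$. Write $\langle t\rangle=(1+t^2)^{1/2}$.

Implied constants may depend on $\phi,\delta,\eta,\ep$. We write $A\lz B$ if $A\ll Z^cB$ with an \emph{absolute} exponent $c$, independent of $\eta$. This notation absorbs logarithms and divisor functions. In such estimates $N,M,Q$ may be replaced by $D^3,D^2,D^{7/2}$.

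We use the following published results.

\begin{itemize}
\item[(T1)] (Hooley \cite{Ho80}.) The equation $x_1^3+x_2^3=x_3^3+x_4^3$ has $O(X^{5/3+\ep})$ solutions with $1\le x_i\le X$ and $\{x_1,x_2\}\ne\{x_3,x_4\}$. In particular $\|f_N\|_4^4\ll N^2$.

\item[(T2)] (Heath-Brown \cite[Theorem 2]{HB95}.) For fixed $\sigma\in[1/2,1)$,
\[
\sum_\chi|L(\sigma+it,\chi)|^4\ll\bigl(X(1+|t|)\bigr)^{1+\ep},
\]
where $\chi$ runs over the primitive quadratic characters of conductor at most $X$.

\item[(T3)] (Vaughan \cite[Theorems 4.1 and 4.2]{Vbook}.) If $(a,q)=1$, then $S(q,a)\ll q^{2/3}$ and
\[
\sum_{1\le x\le X}e\bigl((a/q+\lambda)x^3\bigr)=\frac{S(q,a)}q\int_0^Xe(\lambda t^3)\,dt+O\bigl(q^{1/2+\ep}(1+X^3|\lambda|)^{1/2}\bigr).
\]

\item[(T4)] (Classical; see \cite[Lemma 3.5]{VW}.) For non-zero integers $a,b,c$, the equation $ax^2+by^2=c$ has $O((|abc|X)^\ep)$ integer solutions with $|x|,|y|\le X$.

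\item[(T5)] (Selberg's sieve \cite[Chapter 3]{HR}.) There are real numbers $\theta_d$, for $d\le Z^{1/2}$, with $\theta_1=1$, $|\theta_d|\le1$ and $\sum_{d,d'}\theta_d\theta_{d'}/[d,d']\ll1/\log Z$.

\item[(T6)] (Gauss sums.) The sum $\sum_{x\bmod q}e((Ax^2+cx)/q)$ vanishes unless $(A,q)\mid c$, and has modulus at most $(2q(A,q))^{1/2}$. If $(2A,q)=1$, it equals $\epsilon_q(\frac Aq)q^{1/2}e(-\overline{4A}c^2/q)$. Here $\epsilon_q=1$ or $i$ according as $q\equiv1$ or $3\pmod 4$.
\end{itemize}

The divisor bound gives, for any integer $A\ne0$ and any $|b_z|\le1$,
\begin{equation}\label{sq4}
\int_\T\Bigl|\sum_{1\le z\le2N}b_ze(\beta Az^2)\Bigr|^4d\beta\ll N^{2+\ep}.
\end{equation}

\begin{lemma}\label{orth}
Let $\cM$ be a set of positive integers not exceeding $N$. Suppose that each positive integer up to $N^6$ has at most $B$ divisors in $\cM$. For $m\in\cM$ let $|b_m|\le1$, and let $G_m$ be a trigonometric polynomial with frequencies in $[1,N^4]$. Let $\T=\mathfrak n\cup\mathfrak N$ be a measurable partition. Then
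\[
\sum_{m\in\cM}b_mG_m(m\alpha)=\Phi_1(\alpha)+\Phi_2(\alpha),
\]
where
\[
\|\Phi_1\|_4^4\le16B|\cM|^2\sum_{m\in\cM}\int_{\mathfrak n}|G_m|^4,\qquad
\|\Phi_2\|_2^2\le B\sum_{m\in\cM}\int_{\mathfrak N}|G_m|^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the de la Vall\'ee Poussin kernel of order $\lceil N^4\rceil$, minus the constant $1$. Then $\|\mathcal K\|_1\le4$ and $|\widehat{\mathcal K}|\le1$. Also $\widehat{\mathcal K}(j)=1$ for $1\le|j|\le N^4$, while $\widehat{\mathcal K}(j)=0$ for $j=0$ and for $|j|>N^5$. For a family $u=(u_m)_{m\in\cM}$ of functions on $\T$, define
\[
\mathcal Tu(\alpha)=\sum_{m\in\cM}(\mathcal K*u_m)(m\alpha).
\]
Clearly $\|\mathcal Tu\|_\infty\le4|\cM|\max_m\|u_m\|_\infty$.

The $j$th Fourier coefficient of $\mathcal Tu$ vanishes unless $0<|j|\le N^6$. It then equals
\[
\sum_{m\in\cM,\ m\mid j}\widehat{\mathcal K}(j/m)\widehat u_m(j/m).
\]
Cauchy's inequality and Parseval's identity give $\|\mathcal Tu\|_2^2\le B\sum_m\|u_m\|_2^2$. The Riesz--Thorin theorem on $\cM\times\T$ now gives
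\[
\|\mathcal Tu\|_4^4\le16B|\cM|^2\sum_m\|u_m\|_4^4.
\]
Since $\mathcal K*G_m=G_m$, we may take $\Phi_1=\mathcal T(b_mG_m1_{\mathfrak n})$ and $\Phi_2=\mathcal T(b_mG_m1_{\mathfrak N})$.
\end{proof}

\begin{lemma}\label{osc}
Let $r\le5$. Let $\Omega$ be smooth and supported in $[-2,2]^r$, with derivatives of each order $j$ bounded by $O_j(1)$. Then
\[
\int\Omega(\mathbf t)\,e\Bigl(\sum_i(u_it_i^2-y_it_i)\Bigr)d\mathbf t\ll\prod_i(1+|u_i|)^{-1/2}.
\]
If $|y_i|\ge8(1+|u_i|)$ for some $i$, the integral is $O_A(|y_i|^{-A})$ for every $A>0$.
\end{lemma}

\begin{proof}
The second derivative test gives $\int_{-2}^te(us^2-ys)\,ds\ll(1+|u|)^{-1/2}$ for $|t|\le2$. One integration by parts in each variable proves the first claim. In the second case the $t_i$-derivative of the phase has modulus at least $|y_i|/2$, and we integrate by parts repeatedly in $t_i$.
\end{proof}

\section{Differencing: proof of Theorem \ref{major}}

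Put $W(s,t)=w(s+t)w(s-t)$. This function is even in $t$, and is supported in $1/2\le s\le2$, $|t|\le3/4$. Let $1\le U\le Z^2$, and let $|\xi_l|\le1$. For $p\in\cP$ and $m\in\Z$, define
\[
g_{p,m}(\beta)=\sum_{U\le l<2U}\xi_l\sum_{z\in\Z}W\Bigl(\frac zN,\frac{plm}N\Bigr)e\bigl(\beta(6plz^2+2p^3l^3m^2)\bigr),\qquad
G_m=\sum_{p\in\cP}g_{p,m}.
\]
These sums are even in $m$ and vanish for $|m|>M/U$. Their frequencies lie in $[1,N^4]$.

Let $\mathfrak N$ be the set of $\beta\in\T$ such that $q\langle Q^2(\beta-a/q)\rangle\le R$ for some coprime $a\in\Z$ and $q\ge1$. Let $\mathfrak n$ be its complement. Sections \ref{sec4} and \ref{sec5} prove the following estimates, which are uniform in $U$ and $\xi$.

\begin{proposition}\label{inner}
{\rm(a)} For every $m$ we have $\int_{\mathfrak N}|G_m|^2\lz DR$.

{\rm(b)} Suppose that $\nu(m)=\sum_{d\mid m,\,d\le Z}\rho_d$ is non-negative for all $m\in\Z$, and that $\sum_d|\rho_d|\le Z$. Then
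\[
\sum_{1\le m\le M/U}\nu(m)\int_{\mathfrak n}|G_m|^4\ll\Bigl(\frac{NDU}L\Bigr)^2\sum_{1\le m\le M/U}\nu(m)+N^{10/3-\delta/3}.
\]
\end{proposition}

We now deduce Theorem \ref{major}. For $p\in\cP$, Cauchy's inequality gives the $q$-van der Corput inequality
\[
|f_N(\alpha)|^2\le4D\sum_{r\bmod 2p}\Bigl|\sum_{x\equiv r\ (2p)}w(x/N)e(\alpha x^3)\Bigr|^2 .
\]
Expand the square, and write the two variables as $z\pm ph$ with $z,h\in\Z$. The terms with $h=0$ contribute $O(ND)$, and the terms with $h$ and $-h$ are conjugate. Note that $ND=V$. Averaging over $p$ and using \eqref{diff}, we get
\begin{equation}\label{vdc}
|f_N(\alpha)|^2\ll V+L|\Sigma(\alpha)|,\qquad
\Sigma(\alpha)=\sum_{h\ge1}\sum_{p\in\cP}\sum_zW\Bigl(\frac zN,\frac{ph}N\Bigr)e\bigl(\alpha h(6pz^2+2p^3h^2)\bigr).
\end{equation}

Let $P^+$ and $P^-$ denote the largest and smallest prime factors, with $P^-(1)=\infty$. The \emph{smooth part} of $h$ is its largest divisor composed of primes up to $Z$. We split $\Sigma$ according to the size of the smooth part.

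\paragraph{Smooth part at most $Z$.}
These $h$ are exactly the products $lm$ with $l\le Z$ and $P^-(m)>Z$, and the representation is unique. Split $l$ into ranges $[U,2U)$, with $U$ a power of $2$. Each range contributes $\sum_{m\in\cM}G_m(m\alpha)$, where $\xi_l=1_{l\le Z}$ and
\[
\cM=\{1\le m\le M/U:P^-(m)>Z\}.
\]
In Lemma \ref{orth} we may take $B=2^{6/\eta}\ll1$.

Take $\nu(m)=(\sum_{d\mid m}\theta_d)^2$, with $\theta_d$ from (T5). This satisfies the hypotheses of Proposition \ref{inner}(b) and equals $1$ on $\cM$. Moreover
\[
|\cM|\le\sum_{1\le m\le M/U}\nu(m)\ll\frac M{U\log Z}+Z\ll\frac M{UL}.
\]
The quantity $(NDU/L)^2M/(UL)$ exceeds $N^{10/3-\delta/3}$. Hence Lemma \ref{orth} and Proposition \ref{inner} write this contribution as $\Phi_1+\Phi_2$, with
\begin{equation}\label{typeA}
\|\Phi_1\|_4^4\ll\Bigl(\frac M{UL}\Bigr)^3\Bigl(\frac{NDU}L\Bigr)^2=\frac{N^5}{DUL^5},\qquad
\|\Phi_2\|_2^2\lz NR .
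\end{equation}

\paragraph{Smooth part greater than $Z$.}
List the prime factors of $h$ in non-decreasing order, and let $l$ be the shortest initial product exceeding $Z$. This gives a bijection between these $h=lm$ and the pairs $(l,m)$ with
\[
P^+(l)\le Z,\qquad Z<l\le ZP^+(l),\qquad P^-(m)\ge P^+(l).
\]
The last condition says that the integer $t=\min(P^-(m),Z)-P^+(l)\in[-Z,Z]$ is non-negative. Fourier expansion modulo $2Z+1$ gives
\[
1_{t\ge0}=\sum_{j\bmod 2Z+1}\gamma_j\,e\Bigl(\frac{jt}{2Z+1}\Bigr),\qquad \sum_j|\gamma_j|\ll L .
\]
This separates $l$ from $m$.

After a dyadic split in $l$, this part of $\Sigma$ is a linear combination of sums $\sum_{1\le m\le M/U}b_mG_m(m\alpha)$ with $|b_m|\le1$ and $Z/2<U\le Z^2$. The coefficients have total modulus $O(L^2)$. Apply Lemma \ref{orth} with $B\ll N^{\eta/2}$, and Proposition \ref{inner} with $\nu=1$. Each sum becomes $\Phi_1+\Phi_2$, with
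\begin{equation}\label{typeB}
\|\Phi_1\|_4^4\ll N^{\eta/2}(M/U)^3(NDU)^2\ll N^{5-\eta/2}/D,\qquad\|\Phi_2\|_2^2\lz NR.
\end{equation}

\paragraph{Conclusion.}
Let $F_i$ be $L$ times the modulus of the total contribution of the terms $\Phi_i$. The sum of $U^{-1/4}$ over powers of $2$ converges. Minkowski's inequality, \eqref{typeA} and \eqref{typeB} therefore give
\[
\|F_1\|_4^4\ll\frac{N^5}{DL}=N^2V^2,\qquad\|F_2\|_2^2\lz N^{5/3+\delta}.
\]
With \eqref{vdc} and $\eta$ small, this proves Theorem \ref{major}. \qed

\section{Proof of Proposition \ref{inner}}\label{sec4}

\subsection{Part (a)}
Let $\beta=a/q+\lambda$ with $(a,q)=1$ and $q\langle Q^2\lambda\rangle\le R$. Apply Poisson summation modulo $q$ to the sum over $z$ in $g_{p,m}$. The integral at frequency $c$ is $N$ times an integral as in Lemma \ref{osc}, with $u=6pl\lambda N^2$ and $y=cN/q$. We have
\[
Q^2|\lambda|\le|u|\ll Z^2Q^2|\lambda|,\qquad |y|\ge|c|(N/R)\langle Q^2\lambda\rangle .
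\]
So the frequencies $c\ne0$ contribute $O(1)$. By (T6) and Lemma \ref{osc},
\[
g_{p,m}(\beta)\lz N(p,q)^{1/2}\bigl(q\langle Q^2\lambda\rangle\bigr)^{-1/2}.
\]
Only $O(1)$ primes of $\cP$ divide $q$, so $G_m(\beta)\lz DN(q\langle Q^2\lambda\rangle)^{-1/2}$. Thus
\[
\int_{\mathfrak N}|G_m|^2\lz D^2N^2\sum_{q\le R}\int_{|\lambda|\le R/Q^2}\frac{d\lambda}{\langle Q^2\lambda\rangle}\lz\frac{D^2N^2R}{Q^2}=DR .
\]

\subsection{The square function}
Put $\sigma_m^2=\sum_{p\in\cP}|g_{p,m}|^2$. We claim that
\begin{equation}\label{sigma}
\int_\T\sigma_m^4\ll(NDU/L)^2\quad(m\ne0),\qquad\int_\T\sigma_0^4\lz D^2N^2 .
\end{equation}
By \eqref{sq4} we have $\|g_{p,m}\|_4^4\lz N^2$ for all $m$. This gives the second bound.

For $0<|m|\le M/U$, the quantity $\|g_{p,m}\|_2^2$ is at most the number of solutions of
\[
3lz^2-3l'z'^2=p^2m^2(l'^3-l^3),\qquad U\le l,l'<2U,\quad1\le z,z'\le2N .
\]
There are $O(NU)$ solutions with $l=l'$, and $O(U^2N^\ep)$ others by (T4). So the mean of $\sigma_m^2$ is $O(NDU/L)$.

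Every frequency of $|g_{p,m}|^2$ is a multiple of $p$. A non-zero integer of modulus at most $N^4$ has $O(1)$ divisors in $\cP$. Parseval's identity therefore gives
\[
\int_\T\sigma_m^4\ll(NDU/L)^2+\sum_{p\in\cP}\|g_{p,m}\|_4^4\ll(NDU/L)^2 .
\]

\subsection{Reduction to distinct primes}
Put $\psi(y)=\phi(y/(2Q))-\phi(2y/R)$. Then $\psi\ge0$, $\psi=1$ on $[R,2Q]$, and $\psi$ is supported in $[R/2,4Q]$. Define
\[
\Psi(\beta)=\sum_{q\ge1}\ \sum_{a\in\Z,\ (a,q)=1}\psi\bigl(q\langle Q^2(\beta-a/q)\rangle\bigr).
\]
We claim that
\begin{equation}\label{Psi}
1_{\mathfrak n}\le\Psi\ll1 .
\end{equation}
The lower bound follows from Dirichlet's theorem with $q\le Q$ and $|q\beta-a|\le1/Q$. For the upper bound, the argument of $\psi$ is the length of the primitive vector $(q,Q^2(q\beta-a))$ in a lattice of determinant $Q^2$. If this lattice has a non-zero vector shorter than $Q/4$, all its vectors of length at most $4Q$ are parallel, so at most two are primitive. Otherwise it has only $O(1)$ vectors of length at most $4Q$.

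For $q\le4Q$ put $G_m^{(q)}=\sum_{p\nmid q}g_{p,m}$. Also define the real-valued function
\[
\mathcal O_m^{(q)}=\sum_{\substack{p_1,\dots,p_4\in\cP\ \text{distinct}\\ p_i\nmid q}}g_{p_1,m}\,g_{p_2,m}\,\overline{g_{p_3,m}\,g_{p_4,m}} .
\]
Apply inclusion--exclusion over the partitions of $\{1,2,3,4\}$. A block of size one gives a factor $G_m^{(q)}$ or its conjugate. A block of size $j\ge2$ gives a factor of modulus at most $\sigma_m^j$. Hence
\[
|G_m^{(q)}|^4=\mathcal O_m^{(q)}+O\bigl(|G_m^{(q)}|^2\sigma_m^2+\sigma_m^4\bigr),
\]
and so $|G_m^{(q)}|^4\le2\mathcal O_m^{(q)}+O(\sigma_m^4)$. At most three primes of $\cP$ divide $q$, so $|G_m-G_m^{(q)}|\le3\sigma_m$. We obtain the pointwise inequality
\[
|G_m|^4\le16\,\mathcal O_m^{(q)}+O(\sigma_m^4).
\]
Insert this in each term of $\int_\T\Psi|G_m|^4$. Multiply by $\nu(m)\ge0$ and sum over all $m\in\Z$. By \eqref{sigma} and \eqref{Psi}, the terms $O(\sigma_m^4)$ are acceptable for part (b). It remains to prove that
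\begin{equation}\label{remain}
\sum_{m\in\Z}\nu(m)\sum_{q\ge1}\ \sums_{a\bmod q}\int_\R\psi\bigl(q\langle Q^2\lambda\rangle\bigr)\,\mathcal O_m^{(q)}(a/q+\lambda)\,d\lambda\ll N^{10/3-\delta/3}.
\end{equation}

Expand $\nu$, write $m=dx_5$, and expand the four sums $g_{p_i,m}$. Fix $d\le Z$ and $l_1,\dots,l_4\in[U,2U)$. From now on $\bp=(p_1,\dots,p_4)$ runs over quadruples of distinct primes of $\cP$. With $(\iota_1,\dots,\iota_4)=(1,1,-1,-1)$, put
\[
\varpi=p_1p_2p_3p_4,\qquad A_i=6\iota_ip_il_i\quad(i\le4),\qquad A_5=k=2d^2\sum_{i=1}^4\iota_i(p_il_i)^3,
\]
\[
\cF(\bx)=\sum_{i=1}^5A_ix_i^2,\qquad W_\bp(\bx)=\prod_{i=1}^4W\Bigl(\frac{x_i}N,\frac{p_il_idx_5}N\Bigr),
\]
and
\[
E(\bp)=\sum_{(q,\varpi)=1}\ \sums_{a\bmod q}\int_\R\psi\bigl(q\langle Q^2\lambda\rangle\bigr)\sum_{\bx\in\Z^5}W_\bp(\bx)\,e\bigl((a/q+\lambda)\cF(\bx)\bigr)\,d\lambda .
\]

\begin{proposition}\label{off}
Uniformly in $U,d,l_1,\dots,l_4$,
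\[
\sum_\bp|E(\bp)|\lz D^{11}R^{-1/2}+D^{10-1/16}.
\]
\end{proposition}

The right side is $O(N^{10/3-\delta/2})$. Summing over $d$ and the $l_i$ costs a factor $\lz1$. So for small $\eta$, Proposition \ref{off} implies \eqref{remain} and completes the proof of Proposition \ref{inner}.

\section{Proof of Proposition \ref{off}}\label{sec5}

The four integers $p_il_i$ are distinct. By (T1), there are $\lz D^{5/3}$ quadruples with $k=0$. For each of them, \eqref{Psi}, H\"older's inequality and \eqref{sq4}, applied with $x_5$ fixed, give $E(\bp)\lz MN^2\lz D^8$. Their total is $\lz D^{29/3}$, which is acceptable.

We assume from now on that $k\ne0$. Note that $|k|\lz D^3$.

\subsection{Poisson summation and the integrals}
For $t\ge1$ we have $\sum_{j\ge0}w(t/2^j)=1$. We may therefore replace $\psi(q\langle Q^2\lambda\rangle)$ by one of the $O(L^2)$ non-zero functions
\[
\psi_0(q,\lambda)=\psi\bigl(q\langle Q^2\lambda\rangle\bigr)\,w(q/T)\,w\bigl(\langle Q^2\lambda\rangle/\Lambda\bigr),
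\]
where $T,\Lambda\ge1$ are powers of $2$. Fix $T$ and $\Lambda$, and put
\[
Y=T\Lambda,\qquad\text{so that}\quad R\ll Y\ll Q.
\]
We have $(q\partial_q)^i(\lambda\partial_\lambda)^j\psi_0\ll_{i,j}1$.

By Poisson summation, the corresponding part of $E(\bp)$ is $\sum_{\bc\in\Z^5}E(\bp,\bc)$, where
\[
E(\bp,\bc)=\sum_{(q,\varpi)=1}q^{-5}S_q(\bc)J(q,\bc),\qquad
S_q(\bc)=\sums_{a\bmod q}\ \sum_{\bx\bmod q}e\Bigl(\frac{a\cF(\bx)+\bc\cdot\bx}q\Bigr),
\]
\[
J(q,\bc)=\int_\R\int_{\R^5}\psi_0(q,\lambda)W_\bp(\bx)\,e\bigl(\lambda\cF(\bx)-\bc\cdot\bx/q\bigr)\,d\bx\,d\lambda .
\]
The last definition makes sense for all real $q>0$.

Put $X_i=N$ for $i\le4$, and $X_5=M/(Ud)$. After the substitution $x_i=X_it_i$, the weight $W_\bp$ satisfies the hypotheses of Lemma \ref{osc} uniformly. The parameters are $u_i=\lambda A_iX_i^2$ and $y_i=c_iX_i/q$. Put
\[
\kappa=|k|X_5^2/Q^2\lz1,\qquad\Lambda_\bp=1+\kappa\Lambda\lz\Lambda .
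\]
On the support of $\psi_0$ we have
\begin{equation}\label{usize}
\Lambda\ll1+|u_i|\ll Z^2\Lambda\quad(i\le4),\qquad1+|u_5|\ll\Lambda_\bp\lz1+|u_5| .
\end{equation}

Define
\begin{equation}\label{box}
C=\frac{Z^3Y}N\lz D^{1/2},\qquad C_\bp=\frac{ZT\Lambda_\bp}{X_5}\lz\frac YM\cdot\frac{\Lambda_\bp}\Lambda\lz D^{3/2}.
\end{equation}
If $|c_i|>C$ for some $i\le4$, then $|y_i|\gg Z(|c_i|/C)(1+|u_i|)$. The same holds for $i=5$ with $C_\bp$ in place of $C$. By the second part of Lemma \ref{osc}, with $A$ large in terms of $\eta$, all such pairs $(\bp,\bc)$ contribute $O(1)$ in total. We may thus assume that
\[
|c_1|,\dots,|c_4|\le C,\qquad|c_5|\le C_\bp .
\]
Note that $C<D/2$. Write $\bc'=(c_1,\dots,c_4)$.

Since $\cF$ is a quadratic form, a change of variables gives, for $t>0$,
\[
J(tq,\bc)=t^3\iint\psi_0(tq,\lambda/t^2)W_\bp(t\bx)\,e\bigl(\lambda\cF(\bx)-\bc\cdot\bx/q\bigr)\,d\bx\,d\lambda .
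\]
The phase here does not depend on $t$. Differentiating at $t=1$ shows that $(q\partial_q)^jJ$ is a sum of $O_j(1)$ integrals of the same shape as $J$. Their weights satisfy the same support conditions and derivative bounds. The range of $\lambda$ has length $O(\Lambda/Q^2)$. So Lemma \ref{osc} and \eqref{usize} give
\begin{equation}\label{J}
(q\partial_q)^jJ(q,\bc)\lz N^4M\cdot\frac\Lambda{Q^2}\cdot\Lambda^{-2}\Lambda_\bp^{-1/2}\lz D^7\Lambda^{-1}\Lambda_\bp^{-1/2}\qquad(0\le j\le4).
\end{equation}

\subsection{The sum over $q$}
Put $\Delta=A_1\cdots A_5$ and
\begin{equation}\label{vdef}
v=v(\bp,\bc)=\Delta\sum_{i=1}^5\frac{c_i^2}{A_i}=A_1A_2A_3A_4\,c_5^2+k\,v_0(\bc'),\qquad
v_0(\bc')=\sum_{i\le4}c_i^2\prod_{j\le4,\ j\ne i}A_j .
\end{equation}
By \eqref{box}, $|v|\lz D^7$.

The Chinese remainder theorem and the homogeneity of $\cF$ show that $S_q(\bc)$ is multiplicative in $q$. If $(q,\varpi)=1$, then $(q,A_i)\le6l_i$ for $i\le4$. So (T6) gives
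\begin{equation}\label{Sbad}
S_q(\bc)\lz q^{7/2}(q,k,c_5)^{1/2}\qquad\text{for }(q,\varpi)=1 .
\end{equation}
Now let $q$ be a power of a prime $r\nmid2\Delta v$. By (T6), followed by the substitution $b=-\overline{4a\Delta}\,v$,
\[
S_q(\bc)=\epsilon_q^5q^{5/2}\sums_{a\bmod q}\Bigl(\frac{a\Delta}q\Bigr)e\Bigl(\frac{-\overline{4a\Delta}\,v}q\Bigr)
=\epsilon_q^5q^{5/2}\Bigl(\frac{-v}q\Bigr)\sums_{b\bmod q}\Bigl(\frac bq\Bigr)e\Bigl(\frac bq\Bigr).
\]
The last sum is $\epsilon_rr^{1/2}$ if $q=r$. It vanishes for higher powers, since the character has period $r$. Hence
\begin{equation}\label{Sgood}
S_r(\bc)=\Bigl(\frac vr\Bigr)r^3,\qquad S_{r^j}(\bc)=0\quad(j\ge2)\qquad\text{for }r\nmid2\Delta v .
\end{equation}

For an integer $v$ that is not a square, let $\chi_v$ be the primitive character attached to $\mathbb Q(\sqrt v)$, and put
\[
\cL(v)=\int_\R\frac{|L(\frac12+\eta+it,\chi_v)|}{(1+|t|)^4}\,dt .
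\]
Write $v$ as a square times a square-free number. H\"older's inequality and (T2) then give
\begin{equation}\label{L4}
\sum_{|v|\le X,\ v\text{ not a square}}\cL(v)^4\ll X^{1+\ep}.
\end{equation}

\begin{lemma}\label{three}
Put $\omega=\omega(\bp,\bc)=\bigl((k,c_5)\Lambda/\Lambda_\bp\bigr)^{1/2}$.
\begin{itemize}
\item[\rm(i)] In all cases, $E(\bp,\bc)\lz D^7Y^{-1/2}$.
\item[\rm(ii)] If $v\ne0$, then $E(\bp,\bc)\lz D^7Y^{-1}$.
\item[\rm(iii)] If $v$ is not a square, then $E(\bp,\bc)\lz D^7Y^{-3/2}\,\omega\,\cL(v)$.
\end{itemize}
\end{lemma}

\begin{proof}
All moduli in this proof are coprime to $\varpi$.

(i) We have $\sum_{q\le2T}(q,k)\le2T\tau(|k|)$, where $\tau$ is the divisor function. So \eqref{Sbad} gives $\sum_{q\le2T}|S_q(\bc)|\lz T^{9/2}$. By \eqref{J}, $E(\bp,\bc)\lz D^7\Lambda^{-1}T^{-1/2}\le D^7Y^{-1/2}$.

(ii) Write $q=q_1q_2$, where $q_1\mid(2\Delta v)^\infty$ and $(q_2,2\Delta v)=1$. Then $S_{q_1}(\bc)\lz q_1^4$ by \eqref{Sbad}, and $|S_{q_2}(\bc)|\le q_2^3$ by \eqref{Sgood}. Also
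\begin{equation}\label{rankin}
\sum_{q_1\mid(2\Delta v)^\infty}q_1^{-\eta}\le\prod_{r\mid2\Delta v}(1-r^{-\eta})^{-1}\ll N^\ep .
\end{equation}
In particular there are $\lz1$ possible values $q_1\le2T$. Thus $\sum_{q\le2T}|S_q(\bc)|\lz T^4$, and \eqref{J} gives the claim.

(iii) By \eqref{Sgood}, the Dirichlet series $\mathcal D(s)=\sum_qS_q(\bc)q^{-3-s}$ equals
\[
L(s,\chi_v)\prod_{r\mid2\Delta v}\bigl(1-\chi_v(r)r^{-s}\bigr)\prod_{r\nmid2\Delta v}(1-r^{-2s})\sum_{q_1\mid(2\Delta v)^\infty}\frac{S_{q_1}(\bc)}{q_1^{3+s}} .
\]
The character $\chi_v$ is non-principal. By \eqref{Sbad} and \eqref{rankin}, $\mathcal D(s)$ is therefore holomorphic for $\Re s>1/2$, and
\[
\mathcal D(s)\lz(k,c_5)^{1/2}|L(s,\chi_v)|\qquad(\Re s\ge\tfrac12+\eta).
\]
Let $\widetilde J(s)=\int_0^\infty J(q,\bc)q^{s-3}\,dq$. The integrand is supported in $[T/2,2T]$. Integration by parts and \eqref{J} give
\[
\widetilde J(s)\lz T^{\Re s-2}D^7\Lambda^{-1}\Lambda_\bp^{-1/2}(1+|\Im s|)^{-4}\qquad(\tfrac12\le\Re s\le2).
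\]
By Mellin inversion, $E(\bp,\bc)=\frac1{2\pi i}\int_{(2)}\mathcal D(s)\widetilde J(s)\,ds$. Move the contour to $\Re s=\frac12+\eta$. The claim follows, since $T^\eta\lz1$ and $T^{-3/2}\Lambda^{-1}\Lambda_\bp^{-1/2}=Y^{-3/2}(\Lambda/\Lambda_\bp)^{1/2}$.
\end{proof}

\subsection{The distribution of $v$}
For $i\le4$, \eqref{vdef} gives
\begin{equation}\label{cong}
v\equiv k\,v_0(\bc')\pmod\varpi,\qquad v_0(\bc')\equiv c_i^2\prod_{j\le4,\ j\ne i}A_j\pmod{p_i}.
\end{equation}
The last product is coprime to $p_i$, and $|c_i|<p_i/2$. In particular $v_0(\bc')\ne0$ whenever $\bc'\ne\mathbf0$.

Call $\bp$ \emph{exceptional} if some $p_i$ divides $k$. In that case $p_i$ divides $\sum_{j\ne i}\iota_j(p_jl_j)^3$. If this integer is non-zero, the other three primes leave $O(1)$ choices for $p_i$. If it is zero, two of those three primes determine the third. So there are $O(D^3)$ exceptional quadruples. Since $0<|k|<D^4$, at most three of the $p_i$ divide $k$.

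\begin{lemma}\label{spread}
Let $\cB$ be a set of integers in $[-D^8,D^8]$. The number of pairs $(\bp,\bc)$ with $v(\bp,\bc)\in\cB$ is
\[
\lz D^{21/4}|\cB|^{1/2}+D^{13/4}|\cB| .
\]
\end{lemma}

\begin{proof}
For a class $a\bmod\varpi$, let $\mu_\bp(a)$ count the $\bc'\in[-C,C]^4$ with $kv_0(\bc')\equiv a$. Let $\mu'_\bp(a)$ count the elements of $\cB$ in that class. Given $\bp$, $\bc'$ and $v$, there are at most two values of $c_5$. By \eqref{cong}, the number to be estimated is at most $2\sum_\bp\sum_a\mu_\bp(a)\mu'_\bp(a)$.

If $p_i\nmid k$, the class $a$ determines $c_i$ up to sign. Each $c_i$ has $\lz D^{1/2}$ possible values. So if exactly $j$ of the $p_i$ divide $k$, then $\sum_a\mu_\bp(a)^2\lz D^{2+j/2}$. It follows that
\[
\sum_\bp\sum_a\mu_\bp(a)^2\lz D^4\cdot D^2+D^3\cdot D^{7/2}\ll D^{13/2}.
\]
A non-zero difference of two elements of $\cB$ has $O(1)$ prime divisors in $\cP$. Hence
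\[
\sum_\bp\sum_a\mu'_\bp(a)^2=\sum_{b,b'\in\cB}\#\{\bp:\varpi\mid b-b'\}\ll D^4|\cB|+|\cB|^2 .
\]
Cauchy's inequality finishes the proof.
\end{proof}

\subsection{Summation over $\bp$ and $\bc$}
We bound $\sum|E(\bp,\bc)|$ in four cases, which together cover all pairs.

\paragraph{Case 1: $\bc=\mathbf0$.}
By Lemma \ref{three}(i), the total is $\lz D^{11}Y^{-1/2}\ll D^{11}R^{-1/2}$.

\paragraph{Case 2: $\bc\ne\mathbf0$ and $v=0$.}
Here $\bc'\ne\mathbf0$ by \eqref{vdef}, so $C\ge1$. By \eqref{cong}, for $i\le4$ we have $c_i=0$ unless $p_i\mid k$. Thus $\bp$ is exceptional, there are $O(C^3)$ choices for $\bc'$, and $c_5$ is determined up to sign. By Lemma \ref{three}(i), the total is
\[
\lz D^3(Y/N)^3D^7Y^{-1/2}\ll D^{10}Q^{5/2}N^{-3}\lz D^{10-1/4}.
\]

\paragraph{Case 3: $v\ne0$, and $\bc'=\mathbf0$ or $c_5=0$ or $v$ is a square.}
Fix $\bp$. If $\bc'=\mathbf0$, then $c_5\ne0$, which leaves at most $2C_\bp\lz Y/M$ choices.

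There are $O(C^4)$ non-zero vectors $\bc'$. For each of them $kv_0(\bc')\ne0$. By (T4), the equation
\[
y^2-A_1A_2A_3A_4c_5^2=kv_0(\bc')
\]
has $\lz1$ solutions with $|c_5|\le C_\bp$. So there are $\lz1$ admissible values of $c_5$, including $c_5=0$. By Lemma \ref{three}(ii), the total is
\[
\lz D^{11}Y^{-1}\bigl(Y/M+Y^4/N^4\bigr)\ll D^{11}\bigl(M^{-1}+Q^3N^{-4}\bigr)\lz D^{10-1/2}.
\]

\paragraph{Case 4: $\bc'\ne\mathbf0$, $c_5\ne0$, and $v$ is not a square.}
Let $\sum'$ denote summation over these pairs. We have $\sum_{0<|c_5|\le C_\bp}(k,c_5)\le2C_\bp\tau(|k|)$. So \eqref{box} gives
\begin{equation}\label{omega}
{\sum}'\omega^2\lz D^4\Bigl(\frac YN\Bigr)^4\frac YM=D^{15/2}\Bigl(\frac YQ\Bigr)^5 .
\end{equation}
By \eqref{box} again, the total number of pairs is $\lz D^{15/2}$.

For $K=1,2,4,\dots$, let $n_K$ be the number of pairs with $K<\cL(v)\le2K$. By \eqref{L4}, only $O(L)$ values of $K$ occur, and the corresponding $v$ lie in a set of size $\lz D^7K^{-4}$. Lemma \ref{spread} gives
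\[
n_K\lz D^{35/4}K^{-2}+D^{41/4}K^{-4}.
\]
Combining this with $n_K\lz D^{15/2}$, we find that
\[
K^2n_K\lz D^{35/4}+\min\bigl(D^{15/2}K^2,\ D^{41/4}K^{-2}\bigr)\ll D^{71/8}.
\]
The pairs with $\cL(v)\le1$ contribute $\lz D^{15/2}$ to $\sum'\cL(v)^2$. Hence $\sum'\cL(v)^2\lz D^{71/8}$.

Lemma \ref{three}(iii), Cauchy's inequality and \eqref{omega} now bound the total in this case by
\[
\lz D^7Y^{-3/2}\cdot D^{15/4}(Y/Q)^{5/2}\cdot D^{71/16}\lz D^{7-21/4+15/4+71/16}=D^{10-1/16}.
\]
This proves Proposition \ref{off}, and with it Proposition \ref{inner} and Theorem \ref{major}. \qed

\section{Proofs of Theorems \ref{thm7} and \ref{thm68}}

\subsection{Moments of $f_N$}
Put
\[
\mathcal E_6(N)=N^{10/3}(\log N)^{-1/3},\qquad\mathcal E_7(N)=N^4(\log N)^{-1/2},\qquad\mathcal E_8(N)=N^{14/3+6\delta}.
\]
Let $s\in\{6,7,8\}$, and let $\mathfrak a=\{\alpha:|f_N(\alpha)|\le N^{3/4+\delta}\}$. At each $\alpha\in\mathfrak a$, consider which of $V,F_1,F_2$ is largest. Theorem \ref{major} gives
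\[
|f_N|^s\ll V^{s/2-2}|f_N|^4+V^{s/2-4}F_1^4+N^{(3/4+\delta)(s-4)}F_2^2\qquad\text{on }\mathfrak a .
\]
By (T1), and since $\delta\le1/100$,
\begin{equation}\label{small}
\int_{\mathfrak a}|f_N|^s\ll N^2V^{s/2-2}+N^{(3/4+\delta)(s-4)+5/3+2\delta}\ll\mathcal E_s(N).
\end{equation}
For example, when $s=7$ the two terms are $N^4(\log N)^{-1/2}$ and $N^{47/12+5\delta}$.

Let $H_N(\alpha)$ be the minimum of $q+N^3|q\alpha-a|$ over coprime $a\in\Z$ and $q\ge1$. Dirichlet's theorem gives $1\le H_N\le2N^{3/2}$. The set $\{H_N\le X\}$ has measure $O(X^2N^{-3})$. By (T3) and partial summation,
\[
f_N\ll NH_N^{-1/3}+N^{3/4+\ep}.
\]
So $f_N\ll NH_N^{-1/3}$ outside $\mathfrak a$. Summing over dyadic ranges of $H_N$ and using \eqref{small}, we get
\begin{equation}\label{moments}
\int_\T|f_N|^6\ll\mathcal E_6(N),\qquad
\int_{H_N>X}|f_N|^s\ll\mathcal E_s(N)+N^{s-3}X^{2-s/3}\quad(s=7,8;\ X>0).
\end{equation}

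\subsection{The sixth moment}
Put $N_j=2^{-j}N$ and
\[
f(\alpha)=\sum_{x\ge1}\phi(x/N)e(\alpha x^3)=\sum_{j\ge0}f_{N_j}(\alpha).
\]
The terms with $N_j<N^{1/2}$ sum to $O(N^{1/2})$. Apply \eqref{moments} to the others, and use Minkowski's inequality. This gives $I_6(N)\le\|f\|_6^6\ll\mathcal E_6(N)$, the first assertion of Theorem \ref{thm68}.

\subsection{The asymptotic formulae}
Let $s\in\{7,8\}$ and $N=n^{1/3}$. Every representation of $n$ has all $x_i\le N$, so
\[
R_s(n)=\int_\T f(\alpha)^se(-n\alpha)\,d\alpha .
\]
Put $X=N^{1/2}$, $\mathfrak M=\{H_N\le X\}$ and $\mathfrak m=\T\setminus\mathfrak M$. Note that $N^{s-3}X^{2-s/3}\ll\mathcal E_s(N)$.

On $\mathfrak m$ we have $H_{N_j}\ge8^{-j}H_N>8^{-j}X$. For $N_j\ge N^{1/2}$, \eqref{moments} therefore gives
\[
\int_{\mathfrak m}|f_{N_j}|^s\ll\mathcal E_s(N_j)+8^{-j}N^{s-3}X^{2-s/3}.
\]
By Minkowski's inequality,
\begin{equation}\label{minor}
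\int_{\mathfrak m}|f|^s\ll\mathcal E_s(N).
\end{equation}

The set $\mathfrak M$ is the disjoint union of the arcs $\alpha=a/q+\lambda$ with $(a,q)=1$ and $q(1+N^3|\lambda|)\le X$. On such an arc $H_N(\alpha)=q(1+N^3|\lambda|)$, and (T3) gives
\[
f(\alpha)=q^{-1}S(q,a)I(\lambda)+O\bigl(H_N(\alpha)^{1/2+\ep}\bigr),\qquad I(\lambda)=\int_0^\infty\phi(t/N)e(\lambda t^3)\,dt .
\]
For all $q$ and $\lambda$, the main term is $O\bigl(N(q(1+N^3|\lambda|))^{-1/3}\bigr)$. Replacing $f$ by the main term in the integral over $\mathfrak M$ thus costs
\[
\ll N^{s-1}\int_{\mathfrak M}H_N^{1/2+\ep-(s-1)/3}\ll N^{s-4}X^{1/2+\ep}\ll\mathcal E_s(N).
\]
Extending the resulting sum and integral to all $q\ge1$ and $\lambda\in\R$ costs $O(N^{s-3}X^{2-s/3})$. Together with \eqref{minor}, this gives
\[
R_s(n)=\mathfrak S_s(n)\int_\R I(\lambda)^se(-n\lambda)\,d\lambda+O(\mathcal E_s(N)).
\]

By Fourier inversion, the integral is the value at $n$ of the $s$-fold convolution of the function $\frac13u^{-2/3}\phi(u^{1/3}/N)1_{u>0}$. The factor $\phi$ equals $1$ for $u\le n$. So this value is Dirichlet's integral $\Gamma(4/3)^s\Gamma(s/3)^{-1}n^{s/3-1}$.

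For $s=7$, take $\delta=1/100$ to obtain Theorem \ref{thm7}. For $s=8$, take $\delta$ arbitrarily small to complete the proof of Theorem \ref{thm68}. \qed

\end{document}
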